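\documentclass{article}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}

\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]

\theoremstyle{plain}
\newtheorem{lem}[defn]{Lemma}
\newtheorem{thm}[defn]{Theorem}
\newtheorem{prop}[defn]{Proposition}

\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\rank}{rank}

\newcommand{\F}{\mathbb{F}_p}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\heps}{\hat{\varepsilon}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\norm}[1]{\left\|#1\right\|}

\title{Translation invariant stabilizer codes are not self-correcting in three dimensions}
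\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study Hamiltonians built from a translation invariant family of commuting Pauli checks on qudits of prime dimension, placed on a torus and weakly coupled to a heat bath. The finite syndromes of infinite errors form a module, which determines an algebra of observables on each torus. We show that at every positive temperature all observables relax into this algebra at a rate independent of the size of the system. Conversely, for the usual Hamiltonian at low temperature, each logical operator in the algebra has a dressed version with an exponentially long lifetime. In at most three dimensions the algebra is commutative. It follows that no such model is a self-correcting quantum memory in three dimensions: a thermally encoded qubit is lost in bounded time, and no encoding survives for longer than a constant times the volume.
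\end{abstract}

\section{Introduction}\label{sec:intro}

A self-correcting quantum memory is a local Hamiltonian which protects a qubit from a heat bath for a time growing rapidly, ideally exponentially, with the size of the system. The toric code in four dimensions has this property \cite{DKLP,AHHH}. In two dimensions the toric code relaxes at a rate independent of its size \cite{AFH}, and no stabilizer code has a growing energy barrier \cite{BravyiTerhal}. The long search for a three dimensional example is reviewed in ref. \cite{Review}. Such an example was recently given by Balasubramanian, Davydova and Lin \cite{BDL}. Their stabilizer Hamiltonian is constructed recursively and, like the earlier candidates of refs. \cite{Michnicki,Brell}, it is not translation invariant. This leaves the question whether a translation invariant stabilizer code can be self-correcting in three dimensions.

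Several results point to a negative answer. Yoshida \cite{Yoshida} found string-like logical operators under the additional assumption that the number of logical qubits does not depend on the size. The cubic code \cite{Cubic} violates this assumption, and its lifetime grows as a power of the size up to a temperature dependent cutoff \cite{BravyiHaah}. The closest general result is due to Haah \cite{Haah}: a topologically ordered translation invariant code in three dimensions has a point-like charge, and such a charge can be isolated over a logarithmic energy barrier. This is a statement about the energy landscape, and it does not by itself bound the lifetime of every encoded qubit. Temme \cite{Temme} bounds the relaxation time in terms of a generalized energy barrier, but only for the system as a whole, so the bound is exponentially large when even a classical bit is stable. Ref. \cite{Stengele} proves rapid mixing of the $X$ or $Z$ sector of a CSS code under a spatial mixing hypothesis, which is verified for the toric codes in two and three dimensions (for the star sector in the latter case). As far as we know, the general question has remained open.

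The difficulty is that the checks may satisfy local relations. These give rise to extended excitations, phase transitions and stable classical information, so the system need not thermalize quickly. Without a CSS structure there is also no evident part of the dynamics which could be studied on its own.

We find such a part using a notion of charge related to that of Vrana and Farkas \cite{VranaFarkas}. For homological codes on infinite complexes they describe charges by homology at infinity, that is, by infinite errors with finite boundary, and they measure charges by pairing them with infinite products of stabilizers. Ref. \cite{VranaFarkas} deals with zero temperature. We give a similar description for an arbitrary translation invariant code and show that it decides what survives at positive temperature. The periodic linear functionals on the finite syndromes of infinite errors give logical operators which are stable at low temperature. All other logical operators are destroyed by the motion of charges. The dimension enters through Hilbert's syzygy theorem, which forces the stable operators to commute when it is at most three.

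We use the polynomial formalism of ref. \cite{Haah}, where charges appear as torsion elements; their homological algebra is developed further in ref. \cite{RubaYang}. The use of the Frobenius map to spread out a local relation goes back to ref. \cite{Ledrappier} and is also the source of the fractal operators of ref. \cite{Haah}. Dressed observables and the Peierls argument for their stability come from refs. \cite{AHHH,Bombin}.

Section \ref{sec:results} summarizes the results and their scope, and section \ref{sec:examples} works them out for familiar codes. The proofs begin in section \ref{sec:charges} with the algebra of syndromes and charges. Section \ref{sec:model} defines the Hamiltonian and the bath. In section \ref{sec:dilution} we represent each charge in many distant places, and in section \ref{sec:poincare} we deduce a Poincar\'e inequality. Section \ref{sec:memory} contains the bound on the lifetime and section \ref{sec:stable} its converse.

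\section{Results}\label{sec:results}

We put $q$ qudits of prime dimension $p$ on each site of $\Z^D$. Up to phases, the Pauli operators of finite support, called errors, form a module $P$ over $R=\F[\Z^D]$. A translation invariant code with $m$ checks per site is a map $\sigma:R^m\to P$, and the syndrome of an error is given by a map $\eps:P\to R^m$. The code is placed on a torus $\T=\Z^D/\Lambda$ with shortest period $L$. The Hamiltonian is any sum of bounded terms, each of which is a function of the checks near one site. Neither topological order nor a CSS structure is assumed, and the coupling constants may vary from site to site. The bath at inverse temperature $\beta$ is described by the Davies generator $\cL$ (see section \ref{sec:model}).

Let $V\subseteq R^m$ be the module of those finite syndromes which are produced by a finite or infinite error. Choose generators $\pi:R^{m_1}\to V$ with relations $\nu:R^{m_2}\to R^{m_1}$, and write the syndrome map in terms of the generators as $\eps=\pi\heps$. On the torus we consider the group of errors
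\begin{equation}
K=\{E\mid\heps E\in\im\nu\}.
\end{equation}
These are the logical operators whose syndrome cancels already by virtue of the local relations in $V$. Let $K^\perp$ be the group of errors commuting with $K$, and let $\cT$ be the average over conjugation by $K$. The range of $\cT$ is the algebra spanned by the Pauli operators in $K^\perp$.

The first result holds in every dimension and at every positive temperature. There is a $\gamma>0$ such that on all sufficiently large tori, for every observable $O$,
\begin{equation}
\norm{e^{t\cL}(O-\cT O)}_\beta\le e^{-\gamma t}\norm{O}_\beta,
\end{equation}
where $\norm{O}_\beta^2=\Tr\rho_\beta O^*O$ and $\rho_\beta$ is the Gibbs state (Theorem \ref{thm:decay}). In particular, a logical operator outside $K^\perp$ decays in bounded time, however it is dressed by a function of the syndrome.

The second result is that $K^\perp\subseteq K$ when $D\le3$, so that the range of $\cT$ is commutative (Proposition \ref{prop:commutative}). Together, the two results rule out self-correction. Suppose that a qubit is encoded by any channel whose average output is at most $e^S\rho_\beta$, exposed to the bath for time $t$, and decoded by any channel. Then for $D\le3$ the entanglement fidelity satisfies
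\begin{equation}\label{eq:main}
\mathcal{F}\le\frac12+e^{S/2-\gamma t}
\end{equation}
(Theorem \ref{thm:nogo}). The value $\frac12$ can be reached without storing any quantum information. For a thermal encoding, in which the degrees of freedom other than the logical qudit are in equilibrium, $S$ is bounded and so is the lifetime. For every encoding, including those into the ground space, $S=O(|\T|)$, and the lifetime is at most proportional to the volume.

The third result shows that $K^\perp$ is the right group. For the Hamiltonian counting violated checks and at low temperature, every operator in $K^\perp$ has a dressed version which is conserved on cubic tori for a time exponential in $L$ (Theorem \ref{thm:stable}). Thus in any dimension, thermal encoding protects quantum information at low temperature if and only if $K^\perp$ contains two operators which do not commute.

We do not treat open boundaries or qudits of composite dimension. For encodings into the ground space we prove only the bound by the volume, and we do not claim that it is optimal. For the toric codes ref. \cite{Stengele} gives a better one.

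\section{Examples}\label{sec:examples}

\subsection{Toric code in three dimensions}

The qudits are on the edges of the cubic lattice. A $Z$-type error is a $1$-chain $b$ with syndrome $\partial b$, and an $X$-type error is a $1$-cochain $a$ with syndrome $\partial^Ta$. As in ref. \cite{VranaFarkas}, we write $C^i_{\text{lf}}$ for the cochains of finite support. Every finite $0$-chain bounds an infinite $1$-chain, whereas every finite $2$-cocycle is the coboundary of a finite cochain. Hence $V=C_0\oplus\partial^TC^1_{\text{lf}}$. We may take $\pi(c,a)=(c,\partial^Ta)$ and $\heps(b,a)=(\partial b,a)$, and the kernel of $\pi$ is $0\oplus\partial^TC^0_{\text{lf}}$.

On the torus, $K$ consists of the pairs $(b,a)$ where $b$ is a cycle and $a$ is a coboundary. It is generated by the stabilizers and the string operators, and $K^\perp=K$. The membrane operators decay in bounded time, while the dressed string operators are stable and store classical information. This agrees with the known behaviour of the model \cite{AHHH}.

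\subsection{Toric code in four dimensions}

Here the qudits are on the $2$-cells of $\Z^4$. The first homology and the third locally finite cohomology of $\mathbb{R}^4$ vanish, so $V=\im\eps$. We may take $\pi=\eps$, $\heps=1$ and $\nu=\sigma$. Then $K$ is the stabilizer group and $K^\perp$ contains every logical operator. Theorem \ref{thm:stable} recovers the thermal stability proved in ref. \cite{AHHH}, and we see that the assumption $D\le3$ in eq. \eqref{eq:main} is necessary.

\subsection{Fracton models and homological products}

If there is no finite relation among the checks, as for the cubic code, then $V=R^m$ and $K$ contains all logical operators. In this case not even a classical logical bit survives. The X-cube model \cite{Xcube} has both local relations and immobile charges, and eq. \eqref{eq:main} applies to it without any computation of $K$. The same is true for the homological code on the product of a finite complex with $\mathbb{R}^2$ or $\mathbb{R}^3$, since the finite factor only enlarges the unit cell.

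\section{Syndromes and charges}\label{sec:charges}

Fix a prime $p$ and $D\ge1$. The ring $R=\F[\Z^D]$ of Laurent polynomials is a Noetherian domain, and by Hilbert's syzygy theorem its global dimension is $D$ \cite{Eisenbud}. We identify $R^a$ with the space of finitely supported functions $\Z^D\to\F^a$, with the pairing $\langle u,v\rangle=\sum_xu(x)\cdot v(x)\in\F$. Distances are measured in the supremum norm. A linear map has range at most $r$ if its matrix entries vanish between sites more than $r$ apart. An $R$-linear map $B$ between free modules has finite range. Its transpose $B^T$ with respect to the pairing is again $R$-linear, and has the same rank over $R$.

\begin{defn}
Let $P=R^q\oplus R^q$ and $\lambda(a,b)=(-b,a)$. A \emph{code} is an $R$-linear map $\sigma:R^m\to P$ such that $\sigma^T\lambda\sigma=0$. Its syndrome map is $\eps=\sigma^T\lambda$. The module of \emph{valid syndromes} is
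\begin{equation}
V=\{s\in R^m\mid\langle c,s\rangle=0\text{ for all }c\in\ker\sigma\},
\end{equation}
and the module of \emph{charges} is $V/\im\eps$.
\end{defn}

Since $\lambda^T=\lambda^{-1}=-\lambda$, we have
\begin{equation}\label{eq:basic}
\eps\sigma=0\quad\text{and}\quad\sigma=\lambda\eps^T.
\end{equation}
A finite syndrome is valid iff it defines a linear functional on $\im\sigma$. Such a functional extends to $P$, where it is given by commutation with a possibly infinite error. Thus $V$ consists of the finite syndromes of infinite errors. For the codes of ref. \cite{VranaFarkas} with qudits on $n$-cells, the charges are therefore the images of the maps $H^\infty_{n-1}\to H_{n-1}$ and $H_\infty^n\to H^{n+1}_{\text{lf}}$ from the (co)homology at infinity.

All our modules are finitely generated, so we may fix $R$-linear maps
\begin{equation}
\kappa:R^{m_0}\to R^m,\quad\pi:R^{m_1}\to R^m,\quad\nu:R^{m_2}\to R^{m_1},\quad\heps:P\to R^{m_1}
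\end{equation}
such that
\begin{equation}\label{eq:presentation}
\im\kappa=\ker\sigma,\quad\im\pi=V=\ker\kappa^T,\quad\im\nu=\ker\pi,\quad\pi\heps=\eps.
\end{equation}

\begin{lem}\label{lem:torsion}
There are $\psi\in R$, a homomorphism $\zeta:\Z^D\to\Z$ which is positive and injective on $\supp\psi$, and an $R$-linear map $\theta:R^{m_1}\to P$, such that $\varphi=1-\psi$ satisfies $\eps\theta=\varphi\pi$.
\end{lem}
\begin{proof}
We have $\rank V=m-\rank\kappa=\rank\sigma=\rank\eps$. Hence $V/\im\eps$ is a finitely generated torsion module, and some $\varphi\neq0$ annihilates it. Choose $\zeta$ injective on $\supp\varphi$, and divide $\varphi$ by its term with the smallest value of $\zeta$. This brings it to the required form. The map $\varphi\pi$ takes values in $\im\eps$ and is defined on a free module, so it lifts to $P$.
\end{proof}

The next lemma is the only place where the dimension matters.

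\begin{lem}\label{lem:syzygy}
If $D\le3$, then there are $R$-linear maps $B_1,B_2$ such that
\begin{equation}\label{eq:homotopy}
\heps\lambda\heps^T=\nu B_1+B_2\nu^T.
\end{equation}
\end{lem}
\begin{proof}
The sequence $0\to\ker\pi\to R^{m_1}\to R^m\to R^{m_0}$, with maps $\pi$ and $\kappa^T$, is exact. Thus $\ker\pi$ is a third syzygy module, and it is projective. Choose an $R$-linear map $\nu':\ker\pi\to R^{m_2}$ with $\nu\nu'=1$.

Let $B=\heps\lambda\heps^T$. By eqs. \eqref{eq:basic} and \eqref{eq:presentation}, $B\pi^T=\heps\sigma$ and $\pi\heps\sigma=0$. We can therefore form $h=\nu'\heps\sigma:R^m\to R^{m_2}$, which satisfies $\nu h=B\pi^T$ and $h\kappa=0$. The last equation says that $h^T$ takes values in $\ker\kappa^T=\im\pi$, so $h=B_1\pi^T$ for some $B_1$. Now $(B-\nu B_1)\pi^T=0$. Hence $(B-\nu B_1)^T$ takes values in $\ker\pi=\im\nu$, and it can be written as $\nu B_2^T$.
\end{proof}

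Let $\Lambda\le\Z^D$ be a subgroup of finite index, $\T=\Z^D/\Lambda$, and let $L$ be the length of the shortest nonzero vector in $\Lambda$. We write $R_\Lambda=\F[\T]$ and $P_\Lambda=R_\Lambda^{2q}$. Every $R$-linear map between free modules induces a map on the torus, compatibly with products and transposes, and we denote it by the same letter. Identities between maps remain true on the torus, although equalities between kernels and images may not. From now on, kernels and images are taken on the torus unless we say otherwise.

\begin{defn}\label{def:K}
We let $K=\{E\in P_\Lambda\mid\heps E\in\im\nu\}$ and
\begin{equation}
K^\perp=\{F\in P_\Lambda\mid\langle F,\lambda E\rangle=0\text{ for all }E\in K\}.
\end{equation}
\end{defn}

Equivalently, $K$ is the kernel of the map $P\otimes_RR_\Lambda\to V\otimes_RR_\Lambda$ induced by $\eps$, so it does not depend on the choices in eq. \eqref{eq:presentation}.

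\begin{prop}\label{prop:commutative}
Both $K$ and $K^\perp$ contain $\im\sigma$ and are contained in $\ker\eps$, and
\begin{equation}\label{eq:Kperp}
K^\perp=\lambda\heps^T(\ker\nu^T).
\end{equation}
If $D\le3$, then $K^\perp\subseteq K$.
\end{prop}
\begin{proof}
If $\heps E=\nu y$, then $\eps E=\pi\nu y=0$. Over $R$ the map $\heps\sigma$ factors through $\nu$, because $\pi\heps\sigma=0$. Hence $\im\sigma\subseteq K\subseteq\ker\eps$. As $\im\sigma$ and $\ker\eps$ are each other's complements for the form $\langle\cdot,\lambda\,\cdot\rangle$, the same inclusions hold for $K^\perp$.

The annihilator of $K=\heps^{-1}(\im\nu)$ for $\langle\cdot,\cdot\rangle$ is $\heps^T(\ker\nu^T)$, which gives eq. \eqref{eq:Kperp}. Finally, let $D\le3$ and $F=\lambda\heps^Tu$ with $\nu^Tu=0$. Then $\heps F=\nu B_1u$ by eq. \eqref{eq:homotopy}, so $F\in K$.
\end{proof}

\section{Stabilizer models at positive temperature}\label{sec:model}

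Let $\cH$ be the Hilbert space of $q$ qudits of dimension $p$ at each site of $\T$. For $E=(a,b)\in P_\Lambda$ let $W(E)=X^aZ^b$ be the corresponding product of generalized Pauli matrices. Then $W(E)W(F)$ is a scalar multiple of $W(E+F)$, and
\begin{equation}\label{eq:weyl}
W(E)W(F)=e^{2\pi i\langle E,\lambda F\rangle/p}\,W(F)W(E).
\end{equation}
(In exponents, $\pi$ has its usual meaning.) The checks at the site $x$ are the $m$ operators $W(\sigma\delta)$, where $\delta$ runs over the standard basis vectors of $R_\Lambda^m$ at $x$. All checks commute.

Fix the projection $\Pi_0$ onto one of their joint eigenspaces. By eq. \eqref{eq:weyl}, $W(E)\Pi_0W(E)^*$ projects onto a joint eigenspace which depends only on $s=\eps E$, and we denote it by $\Pi_s$. Each entry of $s$ determines the eigenvalue of the corresponding check. The average of $W(E)\Pi_0W(E)^*$ over $E$ is a scalar, so the projections $\Pi_s$ with $s\in\im\eps$ sum to the identity.

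Fix constants $J$ and $r_1$. The Hamiltonian is $H=\sum_{x\in\T}h_x$, where $h_x$ is self-adjoint, $\norm{h_x}\le J$, and $h_x$ belongs to the algebra generated by the checks within distance $r_1$ of $x$. Thus
\begin{equation}
H=\sum_sU(s)\Pi_s,\qquad U=\sum_{x\in\T}U_x,
\end{equation}
where $|U_x|\le J$ and $U_x(s)$ depends only on the entries of $s$ within distance $r_1$ of $x$. We extend $U_x$ to $R_\Lambda^m$ with these properties, by letting it vanish on the local patterns which do not occur in $\im\eps$. For $0\le\beta<\infty$ let $\mu$ be the probability measure on $P_\Lambda$ with $\mu(E)\propto e^{-\beta U(\eps E)}$. The Gibbs state is
\begin{equation}\label{eq:gibbs}
\rho_\beta=\frac{1}{\Tr\Pi_0}\sum_{E\in P_\Lambda}\mu(E)W(E)\Pi_0W(E)^*,
\end{equation}
and we put $\norm{O}_\beta=(\Tr\rho_\beta O^*O)^{1/2}$.

Let $\cG\subseteq P_\Lambda$ consist of the standard basis vectors and their negatives. The bath couples to the operators $W(g)$ with $g\in\cG$, that is, to $X^{\pm1}$ and $Z^{\pm1}$ on each qudit. The Davies generator \cite{Davies} acts on observables as
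\begin{equation}
\cL(O)=i[H,O]+\sum_{g\in\cG}\sum_\omega G(\omega)\Big(A_{g,\omega}^*OA_{g,\omega}-\frac12\{A_{g,\omega}^*A_{g,\omega},O\}\Big),
\end{equation}
where
\begin{equation}
A_{g,\omega}=\sum_{s:\,U(s)-U(s+\eps g)=\omega}W(g)\Pi_s
\end{equation}
and $G$ is a fixed continuous positive function with $G(-\omega)=e^{-\beta\omega}G(\omega)$. This condition makes $\rho_\beta$ stationary, because $\rho_\beta A_{g,\omega}=e^{\beta\omega}A_{g,\omega}\rho_\beta$ and $A_{g,\omega}^*=A_{-g,-\omega}$.

Below, a \emph{constant} may depend on the code, $J$, $r_1$, $\beta$ and $G$, but not on $\Lambda$ or on the particular terms $h_x$. For each $g$, the difference $U(s)-U(s+\eps g)$ is bounded by a constant and depends on a constant number of entries of $s$. Hence the number of nonzero operators $A_{g,\omega}$ for a given $g$ is bounded by a constant, and their rates $G(\omega)$ lie between two positive constants.

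\begin{lem}\label{lem:davies}
Let $\cT(O)=|K|^{-1}\sum_{E\in K}W(E)^*OW(E)$.
\begin{enumerate}
\item $\cT$ is the orthogonal projection, for $\norm{\cdot}_\beta$, onto the span of the operators $W(F)$ with $F\in K^\perp$. It commutes with $\cL$.
\item There is a constant $c>0$ such that $O_t=e^{t\cL}(O)$ satisfies
\begin{equation}\label{eq:dissipation}
\frac{d}{dt}\norm{O_t}_\beta^2\le-c\sum_{g\in\cG}\norm{[W(g),O_t]}_\beta^2.
\end{equation}
\end{enumerate}
\end{lem}
\begin{proof}
For $E\in K\subseteq\ker\eps$ the operator $W(E)$ commutes with every $\Pi_s$. Conjugation by it therefore preserves $\norm{\cdot}_\beta$, fixes $H$ and multiplies each $A_{g,\omega}$ by a phase. Together with eq. \eqref{eq:weyl}, this gives the first part. For the second part we use the identity
\begin{equation}
\cL(O^*O)-\cL(O)^*O-O^*\cL(O)=\sum_{g,\omega}G(\omega)[A_{g,\omega},O]^*[A_{g,\omega},O].
\end{equation}
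Its expectation in the stationary state $\rho_\beta$ shows that the derivative in eq. \eqref{eq:dissipation} equals $-\sum_{g,\omega}G(\omega)\norm{[A_{g,\omega},O_t]}_\beta^2$. Since $W(g)=\sum_\omega A_{g,\omega}$ has a bounded number of terms, the Cauchy--Schwarz inequality finishes the proof.
\end{proof}

\section{Dilution of charges}\label{sec:dilution}

By Lemma \ref{lem:torsion}, adding a multiple of $\varphi$ to a vector in $R_\Lambda^{m_1}$ changes the corresponding syndrome by the syndrome of an error located nearby. We use this freedom twice. First we push all charges into thin slabs with a large spacing $\ell$. Then we use the empty space to make about $(\log\ell)^2$ copies of each remaining charge, all of bounded size and far from one another.

We write $\delta_j$ for the standard basis vectors of $R_\Lambda^{m_1}$. Each index $j$ is located at a site of $\T$.

\begin{lem}\label{lem:dilution}
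For every positive integer $r$ there are integers $M,C_1\ge2$, depending only on $r$ and the code, with the following property. Let $n\ge2$ and put
\begin{equation}
\ell=M^{n+1},\qquad N=\lfloor n(n-1)/C_1\rfloor.
\end{equation}
If $L$ is large enough in terms of $n$, $r$ and the code, then there is a set $\cJ$ of indices such that the following hold.
\begin{enumerate}
\item There is an $\F$-linear map $Y$ on $R_\Lambda^{m_1}$, of range at most $C_1\ell$, such that $\Gamma=1-\varphi Y$ takes values in the span of $\{\delta_j\mid j\in\cJ\}$.
\item For $j\in\cJ$ and $1\le k\le N$ there are vectors $y_{j,k}$, supported within distance $C_1\ell$ of $j$, such that each $v_{j,k}=\delta_j-\varphi y_{j,k}$ has at most $C_1$ nonzero entries. The supports of the $v_{j,k}$ belonging to distinct pairs $(j,k)$ are more than $r$ apart.
\end{enumerate}
\end{lem}
\begin{proof}
Let $\Psi=\supp\psi$, and let $d$ be a positive integer which bounds $\zeta(z)$ and $\norm{z}_\infty$ for $z\in\Psi$. Then $|\Psi|\le d$. Let $M$ be a power of $p$ with $M>d+3+r\norm{\zeta}_1$. Put $c=m_1(2r+1)^D$ and $C_1=\max\{2c,2d,d^2\}$.

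If $L$ is large, there is a real linear functional $\xi$ with $\xi(\Lambda)\subseteq\ell\Z$ and
\begin{equation}\label{eq:height}
|\xi(z)-\zeta(z)|\le\tfrac12\quad\text{whenever}\quad\norm{z}_\infty\le r+d\ell.
\end{equation}
For $\Lambda=L\Z^D$ we simply round the coefficients of $\zeta$ to multiples of $\ell/L$. In general we use that the dual lattice of $\Lambda$ has Euclidean covering radius at most $D/(2L)$ \cite{Banaszczyk}. The functional $\xi$ defines a height function $\T\to\mathbb{R}/\ell\Z$. Let $\Sigma$ be the set of sites with height in $[0,d+1)$, and let $\cJ$ be the set of indices located in $\Sigma$.

Let $1_\Sigma$ be the restriction to $\Sigma$, and set $\Theta=1_\Sigma+\psi(1-1_\Sigma)$. This map fixes the entries in $\Sigma$ and moves every other entry by the vectors in $\Psi$. Such a step raises the height by at least $\frac12$ and at most $d+\frac12$. A sequence of steps therefore cannot jump over $\Sigma$, and it reaches $\Sigma$ in at most $2\ell$ steps. Hence $\Gamma=\Theta^{2\ell}$ takes values in the vectors supported in $\Sigma$. Since $1-\Theta=\varphi(1-1_\Sigma)$, we have $\Gamma=1-\varphi Y$ with
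\begin{equation}
Y=(1-1_\Sigma)\sum_{i=0}^{2\ell-1}\Theta^i.
\end{equation}
This map has range at most $2d\ell$, which proves the first part.

For the second part, colour the indices greedily with $c$ colours so that distinct indices of the same colour are more than $r$ apart. There are at least $cN$ pairs of integers $n\ge i>i'\ge1$. Assign distinct pairs to the $cN$ combinations of a colour and a number $k\le N$. If $(i,i')$ is assigned to $k$ and the colour of $j$, we let
\begin{equation}
v_{j,k}=\psi^{M^i+M^{i'}}\delta_j,\qquad y_{j,k}=\sum_{a=0}^{M^i+M^{i'}-1}\psi^a\delta_j.
\end{equation}
Then $v_{j,k}=\delta_j-\varphi y_{j,k}$, and $y_{j,k}$ is supported within distance $d\ell$ of $j$. As $M$ is a power of the characteristic, $\psi^{M^i}$ is supported on $M^i\Psi$. So if $j$ is located at $x$, then $v_{j,k}$ is supported on the at most $d^2$ sites
\begin{equation}\label{eq:sites}
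x+M^iz+M^{i'}z',\qquad z,z'\in\Psi.
\end{equation}

Consider two such sites, belonging to distinct pairs $(j,k)$. If they have the same quadruple $(i,i',z,z')$, then the two indices are distinct and have the same colour. The two sites are their translates by a common vector, so they are more than $r$ apart.

Suppose that the quadruples differ. The integer $M^i\zeta(z)+M^{i'}\zeta(z')$ is a multiple of $M$ lying strictly between $0$ and $\ell$, and its digits in base $M$ determine the quadruple. The difference of the two integers therefore has distance at least $M$ from $\ell\Z$. By eq. \eqref{eq:height}, and because both base points lie in $\Sigma$, the heights of the two sites differ by at least $M-d-2$ in $\mathbb{R}/\ell\Z$. On the other hand, the heights of two sites within distance $r$ differ by at most $r\norm{\zeta}_1+\frac12$, which is smaller.
\end{proof}

\section{A Poincar\'e inequality}\label{sec:poincare}

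The copies constructed above fluctuate independently when everything else is held fixed. Their sum is then almost uniformly distributed, so the charges behave as if the temperature were very high. This will allow us to use Dobrushin's criterion \cite{Dobrushin}, in the following well-known form \cite{Wu}.

\begin{lem}\label{lem:dobrushin}
Let $\cA$ be a finite set, and equip $\F^{\cA}$ with a strictly positive probability measure. Let $\Ex_\alpha$ be the conditional expectation given all coordinates except $\alpha$. Let $c_{\alpha\alpha'}$ be the largest total variation distance between the conditional laws of the coordinate $\alpha$ for two configurations differing only at $\alpha'$. If $\sum_{\alpha'\neq\alpha}c_{\alpha\alpha'}\le\frac12$ for every $\alpha$, then every function $\Phi$ satisfies
\begin{equation}
\Var\Phi\le2\sum_{\alpha\in\cA}\Ex|\Phi-\Ex_\alpha\Phi|^2.
\end{equation}
\end{lem}
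\begin{proof}
We may assume that $\Phi$ is real. Let $\osc_\alpha\Phi$ be the largest change of $\Phi$ caused by changing the coordinate $\alpha$. Then $\osc_\alpha\Ex_\alpha\Phi=0$, and $\osc_{\alpha'}\Ex_\alpha\Phi\le\osc_{\alpha'}\Phi+c_{\alpha\alpha'}\osc_\alpha\Phi$ for $\alpha'\neq\alpha$. Hence the self-adjoint operator $|\cA|^{-1}\sum_\alpha\Ex_\alpha$ contracts the seminorm $\sum_\alpha\osc_\alpha$ by the factor $1-1/(2|\cA|)$. This bounds its eigenvalues on nonconstant eigenfunctions, so $\sum_\alpha(1-\Ex_\alpha)\ge\frac12$ on the functions of mean zero.
\end{proof}

For a function $f$ on $P_\Lambda$ we write $\nabla_Ff=f(\cdot+F)-f$, and $\norm{f}_\mu$ for its norm in $L^2(\mu)$.

\begin{prop}\label{prop:poincare}
There are constants $C$ and $L_0$ such that for $L\ge L_0$ the following holds. If $f:P_\Lambda\to\mathbb{C}$ sums to zero over every coset of $K$, then
\begin{equation}\label{eq:poincare}
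\norm{f}_\mu^2\le C\sum_{g\in\cG}\norm{\nabla_gf}_\mu^2.
\end{equation}
\end{prop}
\begin{proof}
Let $r_0$ be a positive integer bounding the range of $\pi$, and apply Lemma \ref{lem:dilution} with $r=2(r_0+r_1)$. The number $n$ will be chosen in the third step, large enough in particular that $N\ge1$.

\emph{Step 1: a group of moves.} Identify $P_\Lambda\oplus R_\Lambda^{m_2}$ with $\F^{\cA}$. For $a=(E,y)$ in this space let
\begin{equation}
\partial_0a=\heps E-\nu y,\qquad\partial a=\Gamma\partial_0a.
\end{equation}
Then $\pi\partial_0a=\eps E$, and $\partial a=\sum_{j\in\cJ}(\partial a)_j\delta_j$. Let $\Omega$ be the group of pairs $(a,b)$, where $a\in\F^{\cA}$ and $b=(b_{j,k})\in\F^{\cJ\times\{1,\ldots,N\}}$, such that
\begin{equation}\label{eq:constraint}
\sum_{k=1}^Nb_{j,k}=(\partial a)_j\quad\text{for all }j\in\cJ.
\end{equation}
We define a homomorphism $\iota:\Omega\to P_\Lambda$ by
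\begin{equation}
\iota(a,b)=E-\theta\Big(Y\partial_0a+\sum_{j,k}b_{j,k}y_{j,k}\Big).
\end{equation}
Put $w_{j,k}=\pi v_{j,k}$. Using $\eps\theta=\varphi\pi$ and then eq. \eqref{eq:constraint}, we get
\begin{equation}\label{eq:syndrome}
\eps\iota(a,b)=\pi\partial a+\sum_{j,k}b_{j,k}\,\pi(v_{j,k}-\delta_j)=\sum_{j,k}b_{j,k}w_{j,k}.
\end{equation}
The pairs $(a,0)$ with $\partial_0a=0$ form a subgroup $\Omega_K\le\Omega$. On it $\iota(a,0)=E$, so $\iota(\Omega_K)=K$ by Definition \ref{def:K}.

\emph{Step 2: factorization.} Fix $E_0\in P_\Lambda$ and let $s_0=\eps E_0$. Equip $\Omega$ with the probability measure proportional to $\mu(E_0+\iota(a,b))$. By the choice of $r$, no term $U_x$ depends on entries from the supports of two different vectors $w_{j,k}$. Hence
\begin{equation}
U\Big(s_0+\sum_{j,k}b_{j,k}w_{j,k}\Big)-U(s_0)=\sum_{j,k}\big(U(s_0+b_{j,k}w_{j,k})-U(s_0)\big).
\end{equation}
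Each summand has modulus at most $2JC_1(r+1)^D$. By eq. \eqref{eq:syndrome}, the measure on $\Omega$ is therefore proportional to $\prod_{j,k}\mu_{j,k}(b_{j,k})$, where each $\mu_{j,k}$ is a probability distribution on $\F$ with
\begin{equation}\label{eq:doeblin}
\mu_{j,k}\ge\frac{c_\beta}{p},\qquad c_\beta=e^{-4\beta JC_1(r+1)^D}.
\end{equation}
Note that $c_\beta$ does not depend on $n$.

Given $a$, the vectors $b_j=(b_{j,k})_{k\le N}$ are independent, and the law of $b_j$ depends only on $(\partial a)_j$. The marginal law of $a$ is proportional to
\begin{equation}\label{eq:marginal}
\prod_{j\in\cJ}\mu_j\big((\partial a)_j\big),\qquad\mu_j=\mu_{j,1}*\cdots*\mu_{j,N}.
\end{equation}
By eq. \eqref{eq:doeblin}, $\mu_j$ is a mixture in which the uniform distribution has weight $1-\eta$, where $\eta=(1-c_\beta)^N$. If $\eta\le\frac12$, then any two values of $\mu_j$ have ratio at most $1+2p\eta$.

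\emph{Step 3: the choice of $n$.} The map $\partial$ has range $O(\ell)$. Each row and each column of its matrix thus has at most $\Delta=C_2\ell^D$ nonzero entries, with an integer $C_2$ independent of $n$. Under the law \eqref{eq:marginal}, the conditional law of a coordinate $a_\alpha$ depends on at most $\Delta^2$ other coordinates, and any two of its probabilities have ratio at most $(1+2p\eta)^\Delta$. Therefore
\begin{equation}\label{eq:influence}
\sum_{\alpha'\neq\alpha}c_{\alpha\alpha'}\le\Delta^2\big((1+2p\eta)^\Delta-1\big).
\end{equation}
Now $\Delta$ grows exponentially in $n$, while $\eta$ decays exponentially in $n^2$. We fix $n$ so large that $\eta\le\frac12$ and the right hand side of eq. \eqref{eq:influence} is at most $\frac12$. This choice is independent of $E_0$ and $\Lambda$, and it determines $L_0$. From now on $\ell$, $N$ and $\Delta$ are constants.

\emph{Step 4: the variance on $\Omega$.} Let $\Phi(a,b)=f(E_0+\iota(a,b))$. The measure on $\Omega$ is invariant under $\Omega_K$, and $\Phi$ sums to zero over each coset of $\Omega_K$. Hence $\Ex\Phi=0$.

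For $j\in\cJ$, let $\Omega_j\le\Omega$ consist of the pairs with $a=0$ and $b_{j'}=0$ for $j'\neq j$. For $\alpha\in\cA$, let $\Omega_\alpha\le\Omega$ consist of the pairs with $a_{\alpha'}=0$ for $\alpha'\neq\alpha$ and $b_j=0$ whenever $\partial_{j\alpha}=0$. Let $\Phi_j$ and $\Phi_\alpha$ be the conditional expectations of $\Phi$ given the coset of the respective subgroup, and let $\bar\Phi=\Ex[\Phi\mid a]$. The Efron--Stein inequality \cite{EfronStein}, applied to the conditionally independent vectors $b_j$, gives
\begin{equation}\label{eq:efronstein}
\Ex|\Phi-\bar\Phi|^2\le\sum_{j\in\cJ}\Ex|\Phi-\Phi_j|^2.
\end{equation}

The function $\Phi_\alpha$ depends only on the $a_{\alpha'}$ with $\alpha'\neq\alpha$ and on the $b_j$ with $\partial_{j\alpha}=0$. The conditional law of these $b_j$ given $a$ does not involve $a_\alpha$, so $\Ex[\Phi_\alpha\mid a]$ does not depend on $a_\alpha$. Among the functions of $a$ with this property, $\Ex_\alpha\bar\Phi$ is the closest to $\bar\Phi$. Thus
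\begin{equation}
\Ex|\bar\Phi-\Ex_\alpha\bar\Phi|^2\le\Ex\big|\Ex[\Phi-\Phi_\alpha\mid a]\big|^2\le\Ex|\Phi-\Phi_\alpha|^2.
\end{equation}
Combining this with Lemma \ref{lem:dobrushin} and eq. \eqref{eq:efronstein}, we obtain
\begin{equation}
\Ex|\Phi|^2=\Ex|\Phi-\bar\Phi|^2+\Var\bar\Phi\le2\sum_{i\in\cJ\sqcup\cA}\Ex|\Phi-\Phi_i|^2.
\end{equation}
Twice a variance is the mean square difference of two independent samples. Bounding the probability of the second sample by $1$, we get
\begin{equation}\label{eq:onOmega}
\Ex|\Phi|^2\le\sum_{i\in\cJ\sqcup\cA}\ \sum_{z\in\Omega_i}\Ex|\Phi(\cdot+z)-\Phi|^2.
\end{equation}

\emph{Step 5: return to errors.} Choose $E_0$ at random, with probability proportional to $\sum_{z\in\Omega}\mu(E_0+\iota z)$. Then $E_0+\iota(a,b)$ has law $\mu$, and the average of eq. \eqref{eq:onOmega} reads
\begin{equation}\label{eq:localmoves}
\nor\!\!
\end{equation}
\vspace{-3em}
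\begin{equation*}
\norm{f}_\mu^2\le\sum_{i\in\cJ\sqcup\cA}\ \sum_{z\in\Omega_i}\norm{\nabla_{\iota z}f}_\mu^2.
\end{equation*}
The order of $\Omega_i$ is at most $p^{1+\Delta N}$, and each site carries a bounded number of indices $i$. By the bounds on $Y$ and $y_{j,k}$, each error $\iota z$ with $z\in\Omega_i$ is supported within a constant distance of $i$. It is therefore a sum $g_1+\cdots+g_h$ of a bounded number of elements of $\cG$, all located within that distance. Translation by a partial sum changes $\mu$ by a bounded factor, so telescoping gives
\begin{equation}
\norm{\nabla_{\iota z}f}_\mu^2\le C'\sum_{k=1}^h\norm{\nabla_{g_k}f}_\mu^2
\end{equation}
with a constant $C'$. When we sum over $i$ and $z$, each $g\in\cG$ occurs a bounded number of times. This proves eq. \eqref{eq:poincare}.
\end{proof}

\section{Memory time}\label{sec:memory}

\begin{thm}\label{thm:decay}
For every $D$, every code and every $\beta<\infty$ there are constants $\gamma>0$ and $L_0$ such that for $L\ge L_0$, all operators $O$ on $\cH$ and all $t\ge0$,
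\begin{equation}
\norm{e^{t\cL}(O-\cT O)}_\beta\le e^{-\gamma t}\norm{O}_\beta.
\end{equation}
\end{thm}
\begin{proof}
To an operator $O$ we associate the matrix valued function
\begin{equation}
f_O(E)=(\Tr\Pi_0)^{-1/2}\,W(E)^*OW(E)\Pi_0.
\end{equation}
We use the Hilbert--Schmidt norm on its values. Then $\norm{f_O}_\mu=\norm{O}_\beta$ by eq. \eqref{eq:gibbs}. The translate of $f_O$ by $F$ is the function associated with $W(F)^*OW(F)$. Consequently,
\begin{equation}
\norm{\nabla_gf_O}_\mu=\norm{W(g)^*OW(g)-O}_\beta=\norm{[W(g),O]}_\beta,
\end{equation}
and $f_O$ sums to zero over every coset of $K$ if $\cT O=0$. Proposition \ref{prop:poincare}, applied to each matrix entry, now gives
\begin{equation}\label{eq:quantumpoincare}
\norm{O}_\beta^2\le C\sum_{g\in\cG}\norm{[W(g),O]}_\beta^2\quad\text{whenever}\quad\cT O=0.
\end{equation}

For arbitrary $O$, let $O_t=e^{t\cL}(O-\cT O)$. By Lemma \ref{lem:davies} we have $\cT O_t=0$ and $\norm{O_0}_\beta\le\norm{O}_\beta$. Eqs. \eqref{eq:dissipation} and \eqref{eq:quantumpoincare} imply $\frac{d}{dt}\norm{O_t}_\beta^2\le-(c/C)\norm{O_t}_\beta^2$, so we can take $\gamma=c/(2C)$.
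\end{proof}

The entanglement fidelity of a channel on a qudit is the overlap between a maximally entangled state and the result of sending one half of it through the channel. For a qubit channel $\mathcal{N}$, with Pauli matrices $\varsigma_1,\varsigma_2,\varsigma_3$, it equals
\begin{equation}\label{eq:fidelity}
\mathcal{F}(\mathcal{N})=\frac14+\frac18\sum_{i=1}^3\Tr\varsigma_i\,\mathcal{N}(\varsigma_i).
\end{equation}
We write $e^{t\cL_*}$ for the evolution of states.

\begin{thm}\label{thm:nogo}
Let $D\le3$, or more generally assume that $K^\perp\subseteq K$. Let $\gamma$ and $L_0$ be as in Theorem \ref{thm:decay}, and let $L\ge L_0$. Let $\mathcal{E}$ be a channel from a qubit to $\cH$ with $\mathcal{E}(I/2)\le e^S\rho_\beta$, and let $\mathcal{D}$ be a channel from $\cH$ to a qubit. Then
\begin{equation}
\mathcal{F}(\mathcal{D}\circ e^{t\cL_*}\circ\mathcal{E})\le\frac12+e^{S/2-\gamma t}.
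\end{equation}
The hypothesis on $\mathcal{E}$ always holds with $S=(2\beta J+q\log p)|\T|$.
\end{thm}
\begin{proof}
By Proposition \ref{prop:commutative}, we have $K^\perp\subseteq K$ in either case. The range of $\cT$ is then a commutative $*$-algebra. The map $\cT$ is a channel and is its own adjoint for the trace, so it consists of a measurement followed by the preparation of a state. The same is true for $\mathcal{N}'=\mathcal{D}\circ\cT\circ e^{t\cL_*}\circ\mathcal{E}$. Applied to one half of a maximally entangled pair, $\mathcal{N}'$ gives a separable state, and hence $\mathcal{F}(\mathcal{N}')\le\frac12$.

Let $\mathcal{N}=\mathcal{D}\circ e^{t\cL_*}\circ\mathcal{E}$. The operators $O_i=\mathcal{D}^*(\varsigma_i)$ are self-adjoint contractions. By Theorem \ref{thm:decay}, the self-adjoint operators $O_i'=e^{t\cL}(O_i-\cT O_i)$ satisfy $\norm{O_i'}_\beta\le e^{-\gamma t}$. By eq. \eqref{eq:fidelity},
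\begin{equation}
\mathcal{F}(\mathcal{N})-\mathcal{F}(\mathcal{N}')=\frac18\sum_{i=1}^3\Tr\mathcal{E}(\varsigma_i)O_i'.
\end{equation}
Let $\tau=\mathcal{E}(I/2)$. The operator $\mathcal{E}(\varsigma_i)$ is the difference of two states whose sum is $2\tau$. Therefore
\begin{equation}
|\Tr\mathcal{E}(\varsigma_i)O_i'|\le2\Tr\tau|O_i'|\le2\big(\Tr\tau(O_i')^2\big)^{1/2}\le2e^{S/2}\norm{O_i'}_\beta,
\end{equation}
which proves the bound. The last statement holds because the smallest eigenvalue of $\rho_\beta$ is at least $p^{-q|\T|}e^{-2\beta J|\T|}$.
\end{proof}

The decoder in this theorem is arbitrary. It may be nonlocal and inefficient, and it may depend on $t$.

\section{Stable observables}\label{sec:stable}

In this section $D$ is arbitrary, and $H$ counts the checks whose eigenvalue differs from that on the range of $\Pi_0$. Thus $U(s)=|s|$ is the number of nonzero entries of $s$. We begin with a Griffiths-type inequality, which holds whatever relations the checks satisfy.

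\begin{lem}\label{lem:peierls}
Let $B$ be a set of checks and $z\in\F^B$. The $\mu$-probability that the syndrome agrees with $z$ on $B$ is at most $e^{-\beta|z|}$.
\end{lem}
\begin{proof}
Let $Z_z$ be the sum of $e^{-\beta|s|+\beta|z|}$ over those $s\in\im\eps$ which agree with $z$ on $B$. The probability is at most $e^{-\beta|z|}Z_z/Z_0$, so it is enough to show that $Z_z\le Z_0$. Write the weight of each entry $s_i$ outside $B$ as $e^{-\beta}+(1-e^{-\beta})1_{\{s_i=0\}}$ and expand the product. This expresses $Z_z$ as a combination, with nonnegative coefficients independent of $z$, of the numbers of solutions of linear systems in which $z$ is the inhomogeneous term. Each such number is largest for $z=0$.
\end{proof}

\begin{thm}\label{thm:stable}
There are $\beta_0$ and $c_0>0$, depending only on the code, such that for $\beta\ge\beta_0$ the following holds on all tori with $L$ sufficiently large. For each $F\in K^\perp$ there is a function $\chi:\im\eps\to\F$ such that the unitary $O=W(F)\sum_se^{-2\pi i\chi(s)/p}\,\Pi_s$ satisfies
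\begin{equation}\label{eq:stable}
\norm{e^{t\cL}(O)-O}_\beta\le Ct|\T|^{3/2}e^{-c_0L}
\end{equation}
with a constant $C$. If $K^\perp\not\subseteq K$, then a qudit can be encoded with average state $\rho_\beta$ and decoded after time $t$ with entanglement fidelity at least $1-Ct|\T|^{3/2}e^{-c_0L}$.
\end{thm}
\begin{proof}
By eq. \eqref{eq:Kperp}, $F=\lambda\heps^Tu$ with $\nu^Tu=0$. Regard $u$ as a periodic function on $\Z^D$. Since $\ker\pi=\im\nu$ over $R$, the formula $\bar u(\pi v)=\langle u,v\rangle$ for $v\in R^{m_1}$ defines a $\Lambda$-invariant linear functional $\bar u:V\to\F$.

Let $r_2\ge1$ be at least twice the range of $\kappa$, and join two sites if their distance is at most $r_2$. Call a set $B\subseteq\T$ \emph{unwound} if all connected components of its preimage in $\Z^D$ are finite. In that case $\Lambda$ permutes the components freely. Let $s\in\im\eps$ be supported in an unwound set $B$. Its periodic lift is annihilated by $\kappa^T$. So is the restriction of the lift to any component, because each equation involves at most one component. These restrictions therefore lie in $V$.

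Let $\chi(s)$ be the sum of $\bar u$ over the restrictions to a set of components containing one from each $\Lambda$-orbit. This is linear in $s$ for fixed $B$. It does not change when $B$ is enlarged to another unwound set, so it depends only on $s$. If the support of $s$ is not unwound, we put $\chi(s)=0$.

Let $r_3$ bound the range of $\eps$. For $g\in\cG$, let $B_g$ be the ball of radius $r_3$ around the site of $g$. If $\supp s\cup B_g$ is unwound, then the lifts of $B_g$ lie in distinct components, and
\begin{equation}
\chi(s+\eps g)-\chi(s)=\chi(\eps g)=\langle u,\heps g\rangle=\langle F,\lambda g\rangle.
\end{equation}
By eq. \eqref{eq:weyl}, this means that
\begin{equation}\label{eq:conserved}
\big(W(g)^*OW(g)-O\big)\Pi_s=0.
\end{equation}

Suppose that $\supp s\cup B_g$ is not unwound and $L\ge12(2r_2+r_3)$. Take an infinite self-avoiding path in its preimage. If the path meets a lift of $B_g$, let $x$ be the centre of that ball, and discard the path up to and including its last visit to the ball. Otherwise let $x$ be the first point of the path. Keep the part of the path before it first gets farther than $L/3$ from $x$. This part avoids all lifts of $B_g$, projects injectively to $\T$, and has at least $n_L=\lceil L/(4r_2)\rceil$ sites.

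Hence eq. \eqref{eq:conserved} holds for all $g$ unless $s$ lies in the set $\mathcal{B}$ of syndromes whose support contains a self-avoiding path with $n_L$ sites. We choose the path, a violated check at each of its sites and the value of that check. Lemma \ref{lem:peierls} then gives
\begin{equation}
\mu(\eps E\in\mathcal{B})\le|\T|\big((2r_2+1)^Dmp\,e^{-\beta}\big)^{n_L}\le|\T|e^{-n_L}
\end{equation}
for $\beta\ge\beta_0=1+\log((2r_2+1)^Dmp)$.

As $F\in\ker\eps$, the operator $O$ commutes with every $\Pi_s$. Therefore
\begin{equation}
\cL(O)=\sum_{s\in\mathcal{B}}\sum_{g\in\cG}G\big(U(s)-U(s+\eps g)\big)\big(W(g)^*OW(g)-O\big)\Pi_s,
\end{equation}
and $\norm{\cL(O)}_\beta\le C|\T|\,\mu(\eps E\in\mathcal{B})^{1/2}$. The semigroup contracts $\norm{\cdot}_\beta$ by eq. \eqref{eq:dissipation}, so $\norm{e^{t\cL}(O)-O}_\beta\le t\norm{\cL(O)}_\beta$. This proves eq. \eqref{eq:stable} with $c_0=1/(8r_2)$.

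If $K^\perp\not\subseteq K=(K^\perp)^\perp$, there are $F_1,F_2\in K^\perp$ with $\langle F_1,\lambda F_2\rangle=1$. The corresponding unitaries $O_1,O_2$ satisfy $O_1O_2=e^{2\pi i/p}O_2O_1$, have scalar $p$th powers and commute with $H$. They thus define a factorization $\cH=\mathbb{C}^p\otimes\cH'$ in which $\rho_\beta=(I/p)\otimes\rho'$. We encode by $\rho\mapsto\rho\otimes\rho'$ and decode by the partial trace. Since $\chi$ is linear in $u$, eq. \eqref{eq:stable} holds for all the products $O_{ab}=O_1^aO_2^b$. The entanglement fidelity is
\begin{equation}
\frac{1}{p^2}\sum_{a,b=0}^{p-1}\Tr\rho_\beta O_{ab}^*\,e^{t\cL}(O_{ab}),
\end{equation}
and the last claim follows from the Cauchy--Schwarz inequality.
\end{proof}

For this Hamiltonian, Theorems \ref{thm:nogo} and \ref{thm:stable} leave only two possibilities on a large cubic torus at low temperature. Either $K^\perp\not\subseteq K$ and a thermally encoded qudit survives for a time exponential in $L$, or $K^\perp\subseteq K$ and every thermally encoded qubit is lost in bounded time. By Proposition \ref{prop:commutative}, the first possibility requires at least four dimensions.

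\end{document}
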